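\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
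\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{The de Almeida--Thouless transition of the Sherrington--Kirkpatrick model with heavy-tailed interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising Sherrington--Kirkpatrick model in a uniform magnetic field with symmetric Pareto couplings of exponent $\alpha\in(0,2)$, known as the L\'evy spin glass. At every temperature below the critical one, we prove that replica symmetry is broken in weak fields and holds in strong fields. As the inverse temperature $\beta$ grows, the transition occurs at fields of order $\beta^{1-1/\alpha}$ if $\alpha>1$, of order $\log\beta$ if $\alpha=1$, and of order one if $\alpha<1$. In zero field, the result excludes the intermediate replica symmetric phase predicted by Cizeau and Bouchaud, which answers a question of Chen, Kim, and Sen.

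\textbf{keywords}: Heavy-tailed matrix, L\'evy spin glass, Replica symmetry breaking, Phase transition
\end{abstract}

\section{Introduction}

The Sherrington--Kirkpatrick (SK) model \cite{SK} is the basic mean-field model of a spin glass. Its phases are distinguished by the overlap of two independent samples from the Gibbs measure. In the replica symmetric phase the overlap concentrates, while in the phase of broken replica symmetry it keeps fluctuating in the thermodynamic limit. De Almeida and Thouless \cite{AT} found that the second phase survives in a magnetic field, up to a critical strength that depends on the temperature.

Cizeau and Bouchaud \cite{CB} introduced a version of the model, the L\'evy spin glass, whose couplings have a power tail of exponent $\alpha<2$. They predicted that in zero field it has a phase that the SK model lacks: an interval of temperatures just below the critical one in which the overlap is nonzero but still concentrated. Later computations by the cavity and replica methods \cite{JEM,NMB} found no such interval and produced a different phase diagram in a field. Chen, Kim, and Sen \cite{CKS} proved that the zero-field overlap vanishes at high temperature when $1<\alpha<2$. They listed the prediction of \cite{CB} as an open problem, together with the phase transition of the overlap for $\alpha\le1$.

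For spherical spins, Kim and Lee \cite{KL} described the phase transition with heavy-tailed interaction. Their key observation is that a few extreme entries govern the relevant quantities, and that the other entries can be controlled through the Hilbert--Schmidt norm. The spherical integral is then given either by a log-determinant or by the largest eigenvalue alone. In this paper we use this idea, one row at a time, to study the overlap of the Ising model in a field.

For comparison, we recall the picture for Gaussian couplings of variance $1/N$, inverse temperature $\beta$, and field $H>0$. The de Almeida--Thouless (AT) condition is
\begin{equation}\label{eq:ATSK}
\beta^2\,\E\sech^4(\beta\sqrt q\,Z+\beta H)\le1,\qquad q=\E\tanh^2(\beta\sqrt q\,Z+\beta H),
\end{equation}
with $Z$ a standard Gaussian. It fails when too many spins feel a local field close to zero. A Gaussian local field rarely cancels $H$, so the critical field in \eqref{eq:ATSK} grows only like $\sqrt{2\log\beta}$.

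In our model a single extreme coupling can cancel the field. A fraction of order $H^{-\alpha}$ of the spins have a negative coupling stronger than $H$. Such a coupling binds two spins into an antiparallel pair, on which a uniform field has no effect. These pairs determine the scale of the critical field, which turns out to be
\begin{equation}\label{eq:Hstar}
H_*(\beta)=\begin{cases}1&\text{if }0<\alpha<1,\\ \log(2+\beta)&\text{if }\alpha=1,\\ \beta^{1-1/\alpha}&\text{if }1<\alpha<2.\end{cases}
\end{equation}

\subsection{Main contribution}

Let $\beta_\alpha$ be the inverse temperature defined in \eqref{eq:betaalpha}. For every $\alpha\in(0,2)$ we prove the following.
\begin{itemize}
\item (Theorem \ref{main}.(i), (ii)) The model is replica symmetric if $\beta<\beta_\alpha$, or if $H\ge CH_*(\beta)$.
\item (Theorem \ref{main}.(iii)) Replica symmetry is broken if $\beta\ge\beta_0>\beta_\alpha$ and $0\le H\le c(\beta_0)H_*(\beta)$.
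\item (Theorem \ref{AT}) At any temperature and field, replica symmetry is broken if all solutions of the cavity equation violate the analogue of \eqref{eq:ATSK}.
\end{itemize}
Thus there is a transition in the field at every $\beta>\beta_\alpha$, and the critical field stays bounded as $\beta\to\infty$ if and only if $\alpha<1$. At $H=0$ replica symmetry is broken for all $\beta>\beta_\alpha$, so the intermediate phase of \cite{CB} does not exist. All statements hold along the full sequence of system sizes, with no perturbation of the Hamiltonian.

There are two main difficulties. In a strong field, the couplings in a row are not absolutely summable when $\alpha\ge1$, so we must use the cancellation of their signs together with the rarity of small local fields. In a weak field, we must turn an instability on a tree into a statement about the Gibbs measure at a given size $N$.

\subsection{Related works}

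For the Gaussian SK model, Toninelli \cite{Ton} proved that the replica symmetric formula fails when \eqref{eq:ATSK} fails. For the converse, see \cite{KN} and the references there. For the L\'evy spin glass, the existence of the limiting free energy for $1<\alpha<2$ was proved in \cite{JL,CKS}, and disorder chaos in \cite{CKS2}. The closest result to ours is in \cite{CKS}. For $1<\alpha<2$ and $H=0$, it shows that the mean square overlap vanishes if $\beta<\beta_\alpha$ and approaches one as $\beta\to\infty$. This does not decide whether the overlap concentrates for $\beta>\beta_\alpha$. The AT line for $1<\alpha<2$ was computed nonrigorously in \cite{JEM}, and we know of no earlier rigorous result on it. For heavy-tailed spherical models, see \cite{KL,Kim}.

The strong couplings form a sparse graph, which relates the model to diluted spin glasses. Replica symmetric regimes of those were studied in \cite{GT,CEJKK,BCS}. The M\'ezard--Parisi formula for their free energy was proved recently \cite{OAI,Pan}; we do not use it.

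Several of our tools have precedents. Recursions for correlations obtained by conditioning on a spin appear in \cite{Wei,ABSY}. The passage from replica symmetry to cavity equations follows the ideas of \cite{CP}. Lemma \ref{lem:det} is an entropy inequality of the kind used in \cite{BS}, and its link between determinants and high-dimensional spheres appears in \cite{CS}. The matrix \eqref{eq:L} is the Bethe Hessian of \cite{SKZ}. The comparison of conductance with percolation in Lemma \ref{lem:treedet} is due to Lyons \cite{Lyo} and Marchal \cite{Mar}.

\subsection{Organization of the paper}

Section \ref{sec:result} contains the definitions and the main results, and Section \ref{sec:prelim} collects the tools. Section \ref{sec:strong} treats the strong field regime and Section \ref{sec:weak} the weak field regime. The lemmas of Section \ref{sec:prelim} are proved in Appendix \ref{app}.

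\section{Definitions and main results}\label{sec:result}

\begin{rem}[Notational remark]
The symbols $o(1)$ and $\Rightarrow$ (convergence in distribution) refer to $N\to\infty$ with $\alpha,\beta,H$ fixed. An event holds with high probability if its probability is $1-o(1)$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. A correlation matrix is a positive semidefinite matrix with unit diagonal.
\end{rem}

\subsection{Definitions}

\begin{defn}[Heavy-tailed interaction]
Fix $\alpha\in(0,2)$ and let $\mu(\dd t)=\frac\alpha2|t|^{-1-\alpha}\dd t$. The couplings $J_{ij}=J_{ji}$, $1\le i<j\le N$, are independent with law $N^{-1}\1\{|t|\ge N^{-1/\alpha}\}\mu(\dd t)$. We set
\begin{equation}\label{eq:betaalpha}
\beta_\alpha=\Big(\int\tanh^2t\,\mu(\dd t)\Big)^{-1/\alpha}.
\end{equation}
\end{defn}

\begin{defn}[Replica symmetry]
For $\beta>0$ and $H\ge0$, the Gibbs measure on $\{-1,1\}^N$ has weights proportional to
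\[
\exp\Big(\beta\sum_{i<j}J_{ij}\sigma_i\sigma_j+\beta H\sum_i\sigma_i\Big).
\]
Let $\la\cdot\ra$ be the average over independent samples $\sigma^1,\sigma^2,\dots$, and let $R=N^{-1}\sum_i\sigma_i^1\sigma_i^2$. Set
\[
V_N=\la R^2\ra-\la R\ra^2\quad\text{if }H>0,\qquad V_N=\la R^4\ra-\la R^2\ra^2\quad\text{if }H=0.
\]
The model is \emph{replica symmetric} if $\E V_N\to0$. \emph{Replica symmetry is broken} if
\[
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\P(V_N\le\delta)=0.
\]
\end{defn}

We use $R^2$ at $H=0$ so that a pair of states exchanged by $\sigma\mapsto-\sigma$ counts as replica symmetric. The second property is stronger than the negation of the first. It says that the overlap fluctuates under the Gibbs measure for nearly every realization of the couplings.

To state the AT condition, let
\begin{equation}\label{eq:ub}
u(t,x)=\frac1\beta\artanh(\tanh\beta t\,\tanh\beta x),\qquad b(t,x)=\partial_xu(t,x)=\frac{\tanh\beta(x+t)-\tanh\beta(x-t)}2.
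\end{equation}

\begin{defn}[Cavity law]
A law $\pi$ on $\R$ is a \emph{cavity law} at $(\beta,H)$ if $H+\sum_ku(t_k,h_k)$ has law $\pi$. Here $(t_k)$ is a Poisson process of intensity $\mu$, listed by decreasing modulus, and the $h_k$ are independent marks with law $\pi$. For such $\pi$, and $h$ with law $\pi$, set
\[
T\varphi(y)=\int\E\big[b(t,y+h)^2\varphi(u(t,y+h))\big]\mu(\dd t),\qquad\Lambda(\pi)=\limsup_{n\to\infty}\big(T^n1(0)\big)^{1/n}.
\]
We call $\pi$ \emph{unstable} if $\Lambda(\pi)>1$.
\end{defn}

The series converges almost surely, because its terms have independent symmetric signs and $|u(t,x)|\le|t|$. The number $\Lambda(\pi)$ is the growth rate of the spin glass susceptibility on a tree; see \eqref{eq:manytoone}.

\subsection{Main results}

\begin{thm}\label{main}
Let $0<\alpha<2$, and let $H_*$ be given by \eqref{eq:Hstar}.
\begin{enumerate}[(i)]
\item If $\beta<\beta_\alpha$, the model is replica symmetric for every $H\ge0$.
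\item There is $C=C(\alpha)$ such that the model is replica symmetric whenever $\beta\ge\beta_\alpha$ and $H\ge CH_*(\beta)$.
\item For every $\beta_0>\beta_\alpha$ there is $c=c(\alpha,\beta_0)>0$ such that replica symmetry is broken whenever $\beta\ge\beta_0$ and $0\le H\le cH_*(\beta)$.
\end{enumerate}
\end{thm}

Part (iii) rests on the following general criterion.

\begin{thm}\label{AT}
Let $\beta>0$ and $H\ge0$. If every cavity law at $(\beta,H)$ is unstable, then replica symmetry is broken.
\end{thm}

For $H=0$ and $1<\alpha<2$, part (i) is in \cite{CKS}. Parts (ii) and (iii) locate the transition up to a constant factor. We do not prove that the two phases are separated by a single curve.

\begin{proof}[Proof of Theorem \ref{main}]
Parts (i) and (ii) follow from Proposition \ref{strong}. Part (iii) follows from Proposition \ref{weak} and Theorem \ref{AT}, which is proved in Section \ref{sec:weak}.
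\end{proof}

\subsection{Strategy of the proof}

In a strong field we study the influence $D_i$ of a spin $i$ on a distant spin. It is an odd function of the $i$-th row of $J$. The Poincar\'e inequality bounds its second moment by the second moment of another such influence, with a weight $W(h)\approx(|h|+1/\beta)^{-\alpha}$, where $h$ is the local field. We show that, even after weighting by $D_i^2$, the local field behaves as if its density near zero were $O(H^{-\alpha})$. The factor $H^{-\alpha}$ is the cost of an extreme entry in the row. The recursion then contracts when
\[
H^{-\alpha}\int_{-1}^1(|x|+1/\beta)^{-\alpha}\dd x\approx(H_*/H)^\alpha
\]
is small. For $\alpha\ge1$, the same extreme entry makes every cavity law unstable when this quantity is large. Fields close to zero require a separate argument, based on a Walsh expansion.

To prove Theorem \ref{AT}, suppose that the overlap concentrates. Then the matrix $(\la\sigma_i\sigma_j\ra)$ has at most one eigenvalue of order $N$. This is the analogue of the low temperature regime of \cite{KL}, where one eigenvalue dominates. After removing a rank-one part and normalizing, we obtain a correlation matrix with Hilbert--Schmidt norm $o(N)$. A spherical integral bounds the log-determinant of every such matrix from above, in terms of its entries on the sparse graph of strong couplings. From an unstable cavity law we construct a matrix that violates this bound.

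\section{Preliminaries}\label{sec:prelim}

\subsection{Properties of heavy-tailed rows}

For a function $F$ of independent uniform signs, let $\partial_lF$ be half of its change when the $l$-th sign is flipped, and let $\cE(F)=\sum_l\E(\partial_lF)^2$. We use the Poincar\'e, logarithmic Sobolev, and entropy inequalities
\begin{equation}\label{eq:cube}
\Var F\le\cE(F),\qquad\Ent F^2\le2\cE(F),\qquad\E[gF^2]\le\Ent F^2+\E F^2\log\E e^g.
\end{equation}
We also use the bounded differences inequality: if $|\partial_lF|\le a_l$ for all $l$, then
\begin{equation}\label{eq:bd}
\P(F-\E F\ge x)\le\exp\Big(-\frac{x^2}{2\sum_la_l^2}\Big),\qquad x\ge0.
\end{equation}
See \cite{BLM} for these. From the definitions,
\begin{equation}\label{eq:tail}
\int\min(1,t^2/M^2)\,\mu(\dd t)=\frac2{2-\alpha}M^{-\alpha},
\end{equation}
and, with $u_\infty(t,x)=\sgn(tx)\min(|t|,|x|)$,
\begin{equation}\label{eq:elem}
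|u(t,x)|\le\min(|t|,|x|),\qquad|u-u_\infty|\le\frac{\log2}{2\beta},\qquad|b(t,x)|\le\tanh\beta|t|.
\end{equation}
Chebyshev's inequality in the signs shows that, under any cavity law, $\P(|h-H|>M)$ is at most \eqref{eq:tail}.

\begin{lem}\label{lem:W}
The function $W(x)=\int b(t,x)^2\mu(\dd t)$ is jointly continuous in $(\beta,x)$. It satisfies $W\le W(0)=(\beta/\beta_\alpha)^\alpha$ and, with $c,C>0$ depending only on $\alpha$,
\[
c(|x|+1/\beta)^{-\alpha}\le W(x)\le C(|x|+1/\beta)^{-\alpha}.
\]
\end{lem}

The proof is in Appendix \ref{app}.

\subsection{The Ising model on the Poisson tree}

Let $\cT$ be the tree with root $o$ in which the couplings $J_w$ from each vertex to its children $w$ form an independent Poisson process of intensity $\mu$. Let $\pi$ be a cavity law. By Kolmogorov's extension theorem there are fields $(h_v)$ with
\[
h_v=H+\sum_{w\text{ child of }v}u(J_w,h_w),
\]
such that the fields in generation $n$ are independent with law $\pi$, given the couplings down to that generation. On a finite subtree $U\ni o$, consider the Ising measure with couplings $J_w$ and with field $H+\sum_wu(J_w,h_w)$ at $v$, where the sum is over the children of $v$ outside $U$. Summing out a leaf shows that these measures are consistent. They define a Markov random field on $\cT$.

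Let $\rho_{vw}$ be the correlation coefficient of $\sigma_v$ and $\sigma_w$, and let $B_{vw}=\Cov(\sigma_v,\sigma_w)/\Var\sigma_w$. Both are multiplicative along paths, since the spins are binary.

Suppose an extra field $y$ is added at the root. The magnetization at $v$ is then $\tanh\beta(y_v+h_v)$, where $y_o=y$ and, for a child $w$ of $v$,
\[
y_w=u(J_w,x_w),\qquad B_{vw}=b(J_w,x_w),\qquad x_w=y_v+h_v-u(J_w,h_w).
\]
Neither $y_v$ nor $B_{ov}$ depends on the subtree below $v$. The Mecke formula gives
\begin{equation}\label{eq:manytoone}
\E\sum_{v\text{ in generation }n}B_{ov}^2\,\varphi(y_v)=T^n\varphi(y).
\end{equation}
The number $B_{ov}$ is the determinant of the $2\times2$ matrix of weights of $(\sigma_o,\sigma_v)$, divided by the product of its column sums. The extra field multiplies the two rows by $e^{\pm\beta y}$. Hence
\begin{equation}\label{eq:harnack}
e^{-4\beta|y|}B_{ov}(0)^2\le B_{ov}(y)^2\le e^{4\beta|y|}B_{ov}(0)^2.
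\end{equation}
Unless stated otherwise, $y=0$. On an edge, $\rho_{vw}^2=B_{vw}B_{wv}\le\tanh^2\beta J_w$.

For $\epsilon\in(0,1)$, call a coupling \emph{strong} if its modulus lies in $[\epsilon,1/\epsilon]$. Let $\cG_\epsilon$ be the graph of strong couplings on $\{1,\dots,N\}$, which is an Erd\H os--R\'enyi graph of bounded mean degree. Let $\cT_\epsilon$ be the component of $o$ in the graph of strong couplings of $\cT$.

\begin{lem}\label{lem:local}
Suppose that replica symmetry is not broken. Then, along a subsequence, there are events $E_N$ with $\lim\P(E_N)>0$, random $N\times N$ correlation matrices $\Gamma$, and a random cavity law $\pi$, such that the following hold conditionally on $E_N$.
\begin{enumerate}[(i)]
\item $\|\Gamma\|_{\HS}/N\to0$ in probability.
\item Fix $\epsilon$ and $r$. The ball of radius $r$ around a uniform vertex of $\cG_\epsilon$, together with the entries of $\Gamma$ indexed by it, converges in distribution to the ball of radius $r$ in $\cT_\epsilon$, together with $(\rho_{vw})$. The tree is constructed from $\pi$.
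\end{enumerate}
\end{lem}

The proof is in Appendix \ref{app}. Limits around a uniform vertex are unimodular, that is, they satisfy the mass transport principle $\E\sum_vF(o,v)=\E\sum_vF(v,o)$ for $F\ge0$. In particular, a property that almost surely fails at the root almost surely fails at every vertex \cite{AL}.

\subsection{A spherical integral bound for the log-determinant}

\begin{lem}\label{lem:det}
Let $d,\delta>0$ and $c\in(0,1)$, and let $\cG$ be an Erd\H os--R\'enyi graph on $N$ vertices with edge probability at most $d/N$. There is $\delta'>0$ such that, with high probability, all correlation matrices $\Gamma\ge cI$ with $\|\Gamma\|_{\HS}\le\delta'N$ satisfy
\[
\log\det\Gamma\le\sum_{ij\in\cG}\log(1-\Gamma_{ij}^2)+\delta N.
\]
\end{lem}

The proof is in Appendix \ref{app}. Note that $\Gamma$ may depend on $\cG$ in any way. Since the summands are nonpositive, the bound also holds for each subgraph of $\cG$.

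\section{Strong field regime}\label{sec:strong}

In this section, constants depend only on $\alpha$ unless stated otherwise.

\begin{prop}\label{strong}
There is $C$ such that, if $\beta<\beta_\alpha$, or if $\beta\ge\beta_\alpha$ and $H\ge CH_*(\beta)$, then
\[
N^{-2}\sum_{i,j}\E\big(\la\sigma_i\sigma_j\ra-\la\sigma_i\ra\la\sigma_j\ra\big)^2\to0.
\]
\end{prop}

If $\Sigma$ and $m$ are the covariance matrix and the mean of $\sigma$, then
\begin{equation}\label{eq:varR}
\la R^2\ra-\la R\ra^2=N^{-2}\big(\|\Sigma\|_{\HS}^2+2m^{\mathsf T}\Sigma m\big).
\end{equation}
The variance of $R^2$ is at most four times that of $R$. Hence the proposition gives $\E V_N\to0$.

We work with a class of systems that is closed under conditioning on a spin. Let $\cF_n$ be the set of pairs $(S,f)$ with $S\subset\{1,\dots,N\}$, $|S|\ge N-n$, $f\in\R^S$, and
\[
\sum_{l\in S}\min(|f_l-H|,1)\le nN^{3/4}.
\]
The system $(S,f)$ has spins in $S$, couplings $J$, and field $f_l$ at $l$. For $i,j\in S$ define
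\[
h_i=\beta^{-1}\artanh\la\sigma_i\ra,\qquad D_i=\tfrac12\big(\la\sigma_j\mid\sigma_i=1\ra-\la\sigma_j\mid\sigma_i=-1\ra\big),
\]
where we suppress $j$ from the notation. Then $|\Cov(\sigma_i,\sigma_j)|\le|D_i|\le1$. A change of $f_l$ alone leaves $h_l-f_l$ and $D_l$ unchanged, and it changes $\la\sigma_j\ra$ by $D_l$ times the change of $\la\sigma_l\ra$.

Let $\bE$ be the expectation over the couplings and over independent uniform $i,j\in S$. Set
\[
X=\sup_n\limsup_{N\to\infty}\sup_{\cF_n}\bE D_i^2,\qquad Y=\sup_n\limsup_{N\to\infty}\sup_{\cF_n}\bE[W(h_i)D_i^2].
\]
Both are finite, and our goal is $X=0$. Below, $(S,f)\in\cF_n$ with $n$ fixed, and all $o(1)$ terms are uniform in $(S,f)$. The integrands are bounded, so we discard events of probability $o(1)$, such as $i=j$ or $|f_i-H|>1$.

Let $\omega=(J_{il})_{l\in S\setminus\{i\}}$ be the $i$-th row. Conditioning on $\sigma_i=\pm1$ gives the systems $(S\setminus\{i\},f\pm\omega)$, whose quantities carry a superscript $\pm$. With $Z^\pm$ their partition functions,
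\begin{equation}\label{eq:hD}
h_i=h(\omega)=f_i+\frac1{2\beta}\log\frac{Z^+}{Z^-},\qquad D_i=D(\omega)=\frac{\la\sigma_j\ra^+-\la\sigma_j\ra^-}2.
\end{equation}
Since $\E\sum_l\min(|\omega_l|,1)=O(N^{1/2})$, these systems lie in $\cF_{n+1}$ with high probability. Their couplings are independent of $\omega$. Thus, with high probability,
\begin{equation}\label{eq:closure}
\frac1N\sum_l\bE[(D_l^\pm)^2\mid i,\omega]\le X+o(1),\qquad\frac1N\sum_l\bE[W(h_l^\pm)(D_l^\pm)^2\mid i,\omega]\le Y+o(1).
\end{equation}
This remains true if a bounded number of entries of $\omega$ are replaced by given values.

The first lemma extracts the cost of an extreme entry.

\begin{lem}\label{lem:extreme}
We have $X\le Y$. If $H\ge4$, then
\[
\Theta:=\bE\big[D_i^2\,\1\{|h_i|\le H/2\}\big]\le CH^{-\alpha}Y+o(1).
\]
\end{lem}

\begin{proof}
Condition on everything except the signs of $\omega$, and write $\E_\pm$ for the average over these signs. The function $D$ is the odd part of $\la\sigma_j\ra^+$. Moreover $|\partial_l\la\sigma_j\ra^+|=|b(\omega_l,x_l)D_l^+|$, where $x_l=h_l^+-\omega_l$. By \eqref{eq:cube},
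\begin{equation}\label{eq:ES}
\E_\pm D^2\le\cE(D)\le\sum_l\E_\pm\big[b(\omega_l,x_l)^2(D_l^+)^2\big].
\end{equation}
Neither $x_l$ nor $D_l^+$ depends on $\omega_l$. Integrating over $\omega_l$ therefore replaces $b^2$ by at most $W(x_l)/N$. Since $\omega_l\to0$ in probability and $W$ is bounded and uniformly continuous, we may then replace $x_l$ by $h_l^+$. Now \eqref{eq:closure} gives $X\le Y$.

By \eqref{eq:hD}, $g=h(\omega)-f_i$ is odd in the signs and $|\partial_lg|\le|\omega_l|$. On $A=\{|h_i|\le H/2\}$ we have $g\le-H/4$. By \eqref{eq:bd}, the conditional probability of $A$ is at most $e^{-a}$, with $a=H^2/(32\sum_l\omega_l^2)$. Applying the entropy inequality to $a\1_A$ gives $a\,\E_\pm[\1_AD^2]\le(2+\log2)\cE(D)$. Together with \eqref{eq:ES},
\[
\E_\pm[\1_AD^2]\le100\,\kappa\,\cE(D),\qquad\kappa=\min\Big(1,\sum_l\omega_l^2/H^2\Big).
\]
In the $l$-th term of \eqref{eq:ES} use $\kappa\le\kappa_l+\min(1,\omega_l^2/H^2)$, where $\kappa_l\le\kappa$ is defined without $\omega_l$. We treat the term with $\kappa_l$ as above, and use $b^2\le1$ in the other term. By \eqref{eq:closure} and \eqref{eq:tail},
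\[
\bE[\kappa\,\cE(D)]\le(\E\kappa)Y+CH^{-\alpha}X+o(1)\le CH^{-\alpha}Y+o(1).\qedhere
\]
\end{proof}

It remains to show that $h_i$ does not accumulate near zero within this event. For this we vary couplings from $i$ to spins that are nearly frozen. The next lemma supplies such spins.

\begin{lem}\label{lem:frozen}
For every $K>0$ there is $C=C(\alpha,K)$ such that the following holds for $\beta\ge\beta_\alpha$ and $H\ge CH_*(\beta)$. With high probability, uniformly over $\cF_n$, at least $2N/3$ sites $l$ satisfy $\la\1\{\sigma_l=-1\}\ra\le e^{-K\beta}$.
\end{lem}

\begin{proof}
Choose $K'=K'(\alpha,K)$ so that $a=K'\beta$ satisfies $a\ge1$ and $20e^{-a}\le e^{-K\beta}$. Let $s=a^{-1/\alpha}$. We may assume that $H\ge\max(4,K')$. Call $l$ \emph{quiet} if $f_l\ge3H/4$,
\[
\sum_m|J_{lm}|\1\{|J_{lm}|>s\}\le\frac H8,\qquad\text{and}\qquad\sum_mJ_{lm}^2\1\{|J_{lm}|\le s\}\le\frac{H^2}{128a}.
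\]
Fix $M$ with $M^{-\alpha}=1/100$. Direct integration gives, with $C'=C'(\alpha,K)$,
\[
\int_{s<|t|\le M}|t|\,\mu(\dd t)\le C'H_*,\qquad a\int_{|t|\le s}t^2\mu(\dd t)\le C'H_*^2.
\]
Apply Chebyshev's inequality to the number of couplings above $M$ and to the two corresponding sums over all pairs. Then apply Markov's inequality over $l$. If $C$ is large, this shows that at least $0.9N$ sites are quiet with high probability.

Let $Q$ be a set of $k$ quiet sites, and condition on all moduli $|J_{lm}|$. The ratio of the Gibbs probabilities of $\{\sigma_Q\equiv-1\}$ and $\{\sigma_Q\equiv1\}$ is $\exp(-2\beta(\sum_Qf_l+g))$. Here $g$ is an odd function of the couplings between $Q$ and its complement, and is $1$-Lipschitz in each of them. Setting those of modulus above $s$ to zero changes $g$ by at most $kH/8$. By \eqref{eq:bd}, the remaining function is below $-kH/8$ with probability at most $e^{-ka}$. Hence the expected Gibbs probability of $\{\sigma_Q\equiv-1\}$ is at most $e^{-ka}+e^{-k\beta H}\le2e^{-ka}$.

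Let $N\xi$ be the number of quiet sites with $\sigma_l=-1$. For every $k$ we obtain $\E\la\xi\ra^k\le\E\la\xi^k\ra\le2e^{-ka}+o(1)$. Therefore $\la\xi\ra\le2e^{-a}$ with high probability. On this event at most $N/10$ quiet sites have $\la\1\{\sigma_l=-1\}\ra>20e^{-a}$.
\end{proof}

Let $p_l(\omega)=\max_\pm\la\1\{\sigma_l=-1\}\ra^\pm$. A coupling to a site with small $p_l$ acts almost as an external field at $i$.

\begin{lem}\label{lem:perturb}
Suppose that $\omega'-\omega$ is supported on $\{l_1,\dots,l_k\}$ and that
\[
\zeta:=\exp\Big(2\beta\sum_l|\omega'_l-\omega_l|\Big)\sum_{r=1}^kp_{l_r}(\omega)\le\frac12.
\]
Let $\omega^{(r)}$ be $\omega$ with the first $r$ of these entries changed. Then $|p_l(\omega')-p_l(\omega)|\le2\zeta$ for all $l$, and
\[
\Big|h(\omega')-h(\omega)-\sum_l(\omega'_l-\omega_l)\Big|\le\frac{2\zeta}\beta,\qquad|D(\omega')-D(\omega)|\le4\zeta\sum_{r=1}^k\sum_\pm|D_{l_r}^\pm(\omega^{(r-1)})|.
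\]
\end{lem}

\begin{proof}
The Gibbs weights are multiplied by $\exp(\pm\beta\sum_l(\omega_l'-\omega_l))\chi^\pm$, where
\[
\chi^\pm=\exp\Big(\pm\beta\sum_l(\omega'_l-\omega_l)(\sigma_l-1)\Big)
\]
satisfies $\la|\chi^\pm-1|\ra^\pm\le\zeta$. So $|\log\la\chi^\pm\ra^\pm|\le2\zeta$, and the probability of any event changes by at most $2\zeta$. The same holds for each $\omega^{(r)}$. In the $r$-th step, $\la\sigma_{l_r}\ra^\pm$ thus changes by at most $8\zeta$, and $\la\sigma_j\ra^\pm$ by at most $8\zeta|D^\pm_{l_r}(\omega^{(r-1)})|$.
\end{proof}

The next lemma is a Wegner-type estimate for $h_i$ with the weight $D_i^2$.

\begin{lem}\label{lem:wegner}
There are $C_1,C_2$ such that, for $\beta\ge\beta_\alpha$ and $H\ge C_1H_*(\beta)$,
\[
\bE\big[W(h_i)D_i^2\,\1\{|h_i|\le1\}\big]\le C_2H_*^\alpha\,\Theta+\tfrac14X+o(1).
\]
\end{lem}

\begin{proof}
Fix an integer $k$ with $k\alpha\ge2+\alpha$. Let $A$ be the least positive integer with $2^A\ge\beta$, so that $2^A\le C\beta$. For $1\le a\le A$ let $I_a=\{t:2^{-a}<|t|\le2^{1-a}\}$. With a large constant $K_0$, chosen at the end, define
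\[
\eta_0=e^{-K_0\beta},\qquad\eta_a=\tfrac14\eta_{a-1}\exp(-2^{3-a}\beta),\qquad\eta_*=\frac{\eta_Ae^{-4k\beta}}{16k}.
\]
Then $\eta_*\ge e^{-K\beta}$ for some $K=K(\alpha,K_0)$. We take $C_1$ so that Lemma \ref{lem:frozen} applies with this $K$, and so that $H\ge4k+8$. The constants $C$ below do not depend on $K_0$. Define the events
\[
F_a=\{\omega_l\in I_a\text{ and }p_l\le\eta_a\text{ for some }l\},\qquad O_a=\{p_l>\eta_a/2\text{ for all }l\text{ with }\omega_l\in I_a\}.
\]
Let $F_0$ be empty and $O_0$ be the sure event. Note that $F_a^c\subset O_a$. Set $\Theta_a=\bE[D^2\1\{|h|\le3\};O_a]$.

Write $\omega[\mathbf l,\mathbf t]$ for the row with the distinct entries $\mathbf l=(l_1,\dots,l_r)$ replaced by $\mathbf t=(t_1,\dots,t_r)$. For $\Psi\ge0$ and large $N$,
\begin{equation}\label{eq:insert}
\E\sum_{\mathbf l}\Psi(\omega,\mathbf l)\1\{\omega_{l_1},\dots,\omega_{l_r}\in I_a\}=N^{-r}\sum_{\mathbf l}\int_{I_a^r}\E\,\Psi(\omega[\mathbf l,\mathbf t],\mathbf l)\,\mu^{\otimes r}(\dd\mathbf t).
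\end{equation}
On the right side, the entries of $\omega$ that get replaced tend to zero in probability.

\emph{Step 1.} We show that
\begin{equation}\label{eq:Thetaa}
\Theta_a\le C2^{-ak\alpha}\Theta+C\eta_0^2X+o(1).
\end{equation}
This is trivial for $a=0$. Let $a\ge1$. By Lemma \ref{lem:frozen} for both conditioned systems, with high probability at least $N/3$ sites have $p_l(\omega)\le\eta_*$. They form at least $(N/4)^k$ tuples $\mathbf l$ of length $k$.

Let $\mathbf l$ be such a tuple, $\mathbf t\in I_a^k$, and $\omega'=\omega[\mathbf l,\mathbf t]$. Lemma \ref{lem:perturb} applies with $\zeta\le\eta_A/16$. If $\omega\in O_a$ and $|h(\omega)|\le3$, it gives $|h(\omega')|\le2k+4\le H/2$ and
\[
\{l:\omega'_l\in I_a,\ p_l(\omega')\le\eta_a/4\}=\{l_1,\dots,l_k\}.
\]
So $\omega'$ determines $\mathbf l$ up to order. The lemma also gives
\[
D(\omega)^2\le2D(\omega')^2+C\eta_0^2\sum_{r,\pm}D_{l_r}^\pm(\omega^{(r-1)})^2.
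\]
We sum over $\mathbf l$, integrate over $\mathbf t$, and take expectations. For the first term we use \eqref{eq:insert}. For the second we drop all restrictions and use \eqref{eq:closure}. The result is
\[
4^{-k}\mu(I_a)^k\,\Theta_a\le2k!\,\Theta+C\eta_0^2\mu(I_a)^kX+o(1).
\]
Since $\mu(I_a)=(1-2^{-\alpha})2^{a\alpha}$, this proves \eqref{eq:Thetaa}.

\emph{Step 2.} Let $\Phi=W(h)D^2\1\{|h|\le1\}$. We bound $\1_{F_a}$ by $\sum_l\1\{\omega_l\in I_a,\ p_l\le\eta_a\}$ and apply \eqref{eq:insert} with $r=1$ to $\bE[\Phi;F_a\setminus F_{a-1}]$.

On the right side, $\omega'=\omega[l,t]$ satisfies $p_l(\omega')\le\eta_a$, $\omega'\notin F_{a-1}$, and $|h(\omega')|\le1$. Apply Lemma \ref{lem:perturb} with the roles of $\omega$ and $\omega'$ exchanged. Since $|t-\omega_l|\le2^{2-a}$, we have $\zeta\le\eta_{a-1}/4$. It follows that $\omega\in O_{a-1}$, that $|h(\omega')-h(\omega)-t|\le\min(1,1/\beta)$, and that $|h(\omega)|\le3$. Also $D(\omega')^2\le2D(\omega)^2+C\eta_0^2\sum_\pm D_l^\pm(\omega)^2$, because $D_l^\pm$ does not depend on the $l$-th entry.

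By Lemma \ref{lem:W}, $W(h(\omega'))\le C(|h(\omega)+t|+1/\beta)^{-\alpha}$. The integral of this bound over $I_a$ with respect to $\mu$ is at most
\[
C2^{a(1+\alpha)}\int_{-1}^1(|x|+1/\beta)^{-\alpha}\dd x\le C2^{a(1+\alpha)}H_*^\alpha.
\]
Therefore
\[
\bE[\Phi;F_a\setminus F_{a-1}]\le C2^{a(1+\alpha)}H_*^\alpha\,(\Theta_{a-1}+\eta_0^2X)+o(1).
\]
Finally, $\bE[\Phi;F_A^c]\le C\beta^\alpha\Theta_A$. These events cover the probability space. Summing over $a$ and using \eqref{eq:Thetaa},
\[
\bE\Phi\le CH_*^\alpha\,\Theta+C\beta^5e^{-2K_0\beta}X+o(1).
\]
We choose $K_0$ so that the coefficient of $X$ is at most $1/4$ for all $\beta\ge\beta_\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strong}]
By Lemmas \ref{lem:W} and \ref{lem:extreme}, $X\le Y\le(\beta/\beta_\alpha)^\alpha X$. So $X=0$ if $\beta<\beta_\alpha$.

Let $\beta\ge\beta_\alpha$, so that $H_*$ is bounded below. We have $W(x)\le C$ for $|x|>1$ and $W(x)\le CH^{-\alpha}$ for $|x|>H/2$. If $H/H_*$ is large, Lemmas \ref{lem:extreme} and \ref{lem:wegner} give
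\[
\bE[W(h_i)D_i^2]\le CH_*^\alpha\Theta+\big(\tfrac14+CH^{-\alpha}\big)X+o(1)\le\big(\tfrac14+C(H_*/H)^\alpha\big)Y+o(1).
\]
Hence $Y\le Y/2$ once $H/H_*$ exceeds a constant, and $X=Y=0$.
\end{proof}

\section{Weak field regime}\label{sec:weak}

We first prove that the cavity laws are unstable in a weak field, and then prove Theorem \ref{AT}.

\begin{prop}\label{weak}
For every $\beta_0>\beta_\alpha$ there is $c>0$ such that every cavity law with $\beta\ge\beta_0$ and $0\le H\le cH_*(\beta)$ is unstable.
\end{prop}

\begin{proof}
Since $\mu$ is symmetric, $T\varphi$ depends only on the even part of $\varphi$. Thus $T^n1(0)=\bar T^n1(0)$, where $\bar T\varphi$ is the even part of $T\varphi$. It therefore suffices to find a bounded even $\varphi\ge0$ with $\varphi(0)>0$ and $\bar T\varphi\ge(1+\delta)\varphi$ for some $\delta>0$.

\emph{Step 1: laws close to $\delta_0$.} By Lemma \ref{lem:W}, there are $s_0\in(0,1)$ and $w>1$ such that $W(x)\ge w$ for all $|x|\le s_0$ and $\beta\ge\beta_0$. Let $\varphi(y)=(s_0-|y|)_+$. Since $\varphi(u(t,x))\ge\varphi(x)$,
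\[
\bar T\varphi(y)\ge\frac w2\,\E[\varphi(y+h)+\varphi(y-h)].
\]
Choose $\theta\in(0,1)$ with $w(1-\theta)^2>1$, and let $s=\theta s_0$. If $|h|\le s$, then $\frac12(\varphi(y+h)+\varphi(y-h))\ge(1-\theta)\varphi(y)$. This follows from convexity on a half-line if $|y|\ge|h|$, and otherwise the left side is at least $s_0-|h|$. So $\pi$ is unstable if $\P(|h|>s)\le s$. From now on we assume that
\begin{equation}\label{eq:spread}
\P(|h|>s)>s.
\end{equation}

\emph{Step 2: $\alpha\ge1$ and $\beta$ large.} Here constants depend on $\alpha$ and $\beta_0$. The variable $h-H$ is a Poisson sum. Its intensity $\nu$ is the image of $\mu\otimes\pi$ under $u$, and is symmetric. For $|x|>s$, the map $t\mapsto|u(t,x)|$ is increasing and $1$-Lipschitz on $[0,s]$. By \eqref{eq:elem} its range contains $[0,s/2]$ if $\beta$ is large. By \eqref{eq:spread}, $\nu$ dominates the measure $\nu_1$ with density $\alpha s/2$ on $[-s/2,s/2]$.

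Fix $M\ge1$ for which \eqref{eq:tail} is at most $1/2$. If $H\ge M+2$, let $\nu_2$ be the restriction of $\nu$ to $\{x:||x|-H|\le M+1\}$. Otherwise let $\nu_2=0$. In the first case, a coupling with $|t|\ge2H$ and a mark within $M$ of $H$ produce a point of this set, by \eqref{eq:elem}. So the mass of $\nu_2$ lies between $cH^{-\alpha}$ and $1$.

Write $h=H+\xi_1+\xi_2+\xi_3$, with independent Poisson sums of intensities $\nu_1$, $\nu_2$, and $\nu-\nu_1-\nu_2$. We have $\P(|\xi_3|\le M)\ge1/2$. With probability at least $c(1+H)^{-\alpha}$ we have $|H+\xi_2|\le M+2$; if $\nu_2\ne0$, it suffices that $\xi_2$ consists of a single negative point. The law of $\xi_1$ dominates a constant multiple of Lebesgue measure on $[-2M-4,2M+4]$. Hence
\[
\pi(\dd x)\ge c(1+H)^{-\alpha}\dd x\quad\text{on }[-2,2].
\]
Let $\varphi=\1_{[-1,1]}$. We have $|b(t,x)|\ge\tanh1$ if $|t|\ge|x|+1/\beta$. So, for $|y|\le1$,
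\[
T\varphi(y)\ge c\int_{2/\beta\le|t|\le1}\P(|y+h|\le|t|/2)\,\mu(\dd t)\ge c'\Big(\frac{H_*(\beta)}{1+H}\Big)^\alpha.
\]
Since $H_*(\beta)\to\infty$, this is at least $2$ when $\beta$ is large and $H/H_*$ is small.

\emph{Step 3: the zero-field limit.} Suppose that the proposition fails. Then there are cavity laws $\pi_n$ at $(\beta_n,H_n)$ that are not unstable, with $\beta_n\ge\beta_0$ and $H_n/H_*(\beta_n)\to0$. By Step 2, $\beta_n$ is bounded if $\alpha\ge1$. Hence $H_n\to0$ in all cases. By \eqref{eq:tail} we may assume that $\pi_n\to\pi$ weakly and $\beta_n\to\beta\in[\beta_0,\infty]$, where $\beta=\infty$ occurs only if $\alpha<1$.

Write $m(x)=\tanh\beta x$. If $\beta=\infty$, take $m=\sgn$, $u=u_\infty$, and $b(t,x)=\sgn(t)\1\{|x|<|t|\}$. The terms of the cavity equation with $|t|<\epsilon$ have total variance $O(\epsilon^{2-\alpha})$, uniformly in $n$. So $\pi$ is a cavity law at $(\beta,0)$, and in particular it is symmetric. By \eqref{eq:spread}, $\P(|h|\ge s)\ge s$. Its L\'evy measure is therefore infinite, and $\pi$ has no atoms \cite[Theorem 27.4]{Sato}.

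Let $T$ be the operator of the limit, and set
\[
\psi(y)=\tfrac14\E\big(m(y+h)-m(y-h)\big)^2.
\]
This function is even and continuous, is positive at $0$, and vanishes at infinity. We claim that
\begin{equation}\label{eq:strict}
T\psi(y)>\psi(y)\quad\text{for all }y.
\end{equation}
Write $h=\sum_k\varepsilon_ka_k$ with $a_k=|u(t_k,h_k)|$ and independent uniform signs $\varepsilon_k$. Given $(a_k)$, let $\widehat F(S)$ be the Walsh coefficients of $F=m(y+h)$. Then $\psi(y)=\E\sum_{|S|\text{ odd}}\widehat F(S)^2$.

In a system of two spins with fields $x,h'$ and coupling $t$, the first magnetization is an affine function of the second as $h'$ varies, with slope $b(t,x)$. Hence
\[
m(x+u(t,h'))-m(x-u(t,h'))=b(t,x)\big[m(u(t,x)+h')-m(u(t,x)-h')\big].
\]
For $\beta=\infty$ this can be checked directly, outside a null set. The Mecke formula now gives
\[
T\psi(y)=\E\sum_k(\partial_kF)^2=\E\sum_S|S|\,\widehat F(S)^2.
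\]
So \eqref{eq:strict} holds unless $F$ is almost surely an affine function of the signs. We exclude this in each case.

Let $\beta<\infty$, and relabel so that $a_1,a_2,a_3>0$. The mixed difference of $F$ in $\varepsilon_1,\varepsilon_2$ is a nonzero multiple of $b(a_1,z+a_2)-b(a_1,z-a_2)$, where $z=y+\sum_{k\ge3}\varepsilon_ka_k$. The function $b(a_1,x)$ is strictly decreasing in $|x|$, so the difference vanishes only if $z=0$. But $z\ne0$ for at least one value of $\varepsilon_3$.

Let $\beta=\infty$. An affine function with values $\pm1$ is constant or equals $\pm\varepsilon_k$ for some $k$. For $F$, the first case requires $\sum_ka_k\le|y|$, and the second requires $\sum_ka_k\le2\max_ka_k$. Both fail if no $a_k$ exceeds $s$ and sufficiently many lie in $[s/2,s]$, which has positive probability. This proves \eqref{eq:strict}.

Choose $K$ with $K^{-\alpha}=1/2$. Let $\chi$ be even and continuous with values in $[0,1]$, equal to $0$ on $[-K,K]$ and to $1$ outside $[-K-1,K+1]$. By \eqref{eq:elem}, $T\chi\le1/2$. By Fatou's lemma $T\psi$ is lower semicontinuous, so $T\psi-\psi\ge\delta$ on $[-K-1,K+1]$ for some $\delta>0$. Considering this interval and its complement separately, we get
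\[
T(\psi-\delta\chi)\ge\psi-\delta\chi+\delta/2\quad\text{on }\R.
\]
Thus $\varphi=(\psi-\delta\chi)_+$ is continuous with compact support, and $T\varphi\ge\varphi+\delta/2$ on its support.

Let $T_n$ be the operator of $\pi_n$. If $y_n\to y$, then $\liminf_nT_n\varphi(y_n)\ge T\varphi(y)$, by Skorokhod's representation and Fatou's lemma. By compactness, $T_n\varphi\ge\varphi+\delta/4$ on the support of $\varphi$ for large $n$. Since $\varphi\le1$ and $\varphi(0)>0$, the law $\pi_n$ is unstable. This is a contradiction.
\end{proof}

We turn to Theorem \ref{AT}. From now on constants may depend on $\beta$ and $H$. Let $\cG_{\epsilon,d}$ consist of the edges of $\cG_\epsilon$ whose two endpoints have degree at most $d$. Let $\cT_{\epsilon,d}$ be the component of the root in the corresponding subgraph of $\cT_\epsilon$. In \emph{$\rho^2$-percolation}, each edge $vw$ is open independently with probability $\rho_{vw}^2$.

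\begin{lem}\label{lem:perc}
If $\pi$ is unstable, then there are $\epsilon\in\{1/2,1/3,\dots\}$ and an integer $d$ such that, with positive probability, the root lies in an infinite cluster of $\rho^2$-percolation on $\cT_{\epsilon,d}$.
\end{lem}

\begin{proof}
Call a descending path \emph{regular} if its couplings are strong and each of its vertices, except possibly the last, has fewer than $d$ children with a strong coupling. Let $T_*$ be defined by \eqref{eq:manytoone} with $n=1$ and the sum restricted to regular paths. Then $T_*^n$ is given by the same restricted sum in generation $n$. Let $a_n=T_*^n1(0)$. Since $|y_v|\le1/\epsilon$ along a regular path, \eqref{eq:harnack} gives $C^{-1}a_na_k\le a_{n+k}\le Ca_na_k$. Hence $C^{-1}\lambda^n\le a_n\le C\lambda^n$ for some $\lambda>0$.

We choose $\epsilon$ and $d$ so that $\lambda>1$. Let $K^{-\alpha}=1/2$, and let $q_n=\E\sum_vB_{ov}^2\1\{|J_v|\le K\}$, with the sum over generation $n$. Then $T^n1(0)\le q_n+\frac12T^{n-1}1(0)$. As $\pi$ is unstable, $q_n>2e^{4\beta K}$ for some $n$. By monotone convergence this persists when the sum is restricted to regular paths, if $\epsilon$ is small and $d$ is large. By \eqref{eq:harnack}, $T_*^n\1_{[-K,K]}\ge2\cdot\1_{[-K,K]}$, and so $\lambda>1$.

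Let $Z_n$ be the number of open regular paths of length $n$ from $o$. We have $\rho_{ov}^2\ge B_{ov}^2\sech^2\beta(y_v+h_v)$, and in the Mecke formula $h_v$ is independent of $(B_{ov},y_v)$. Hence $\E Z_n\ge ca_n$.

For the second moment, let $v$ be a descendant of $w$, reached through a child $w'$ with a strong coupling. From $b(t,x)=\frac\beta2\int_{-t}^t\sech^2\beta(x+s)\,\dd s$ we get $|B_{ww'}|\le C\Var\sigma_w$. Together with \eqref{eq:harnack},
\[
\rho_{wv}^2\le\frac{B_{ww'}^2B_{w'v}^2}{\Var\sigma_w}\le C\widetilde B_{w'v}^2.
\]
Here $\widetilde B_{w'v}$ is computed in the subtree of $w'$ with no extra field. It does not depend on the subtree below $v$.

Two paths that separate at $w$ and end at $v_1,v_2$ are both open with probability $\rho_{ow}^2\rho_{wv_1}^2\rho_{wv_2}^2$. The three resulting factors $\widetilde B$ depend on disjoint parts of the tree. By the Mecke formula,
\[
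\E Z_n^2\le C\sum_{k=0}^n\lambda^k\lambda^{2(n-k)}\le C'\lambda^{2n}.
\]
So $\P(Z_n>0)\ge(\E Z_n)^2/\E Z_n^2$ is bounded below. With positive probability there is an infinite open regular path from $o$, and such a path lies in $\cT_{\epsilon,d}$.
\end{proof}

For a graph with edge marks $\rho_{ij}\in(-1,1)$, define a symmetric matrix $L$ by
\begin{equation}\label{eq:L}
L_{ii}=1+\sum_{j\sim i}\frac{\rho_{ij}^2}{1-\rho_{ij}^2},\qquad L_{ij}=-\frac{\rho_{ij}}{1-\rho_{ij}^2}\quad(i\sim j),
\end{equation}
with all other entries zero. Percolation forces a strict inequality for its log-determinant.

\begin{lem}\label{lem:treedet}
Consider a unimodular random tree with uniformly bounded degrees and marks $|\rho_{ij}|\le\rho_0<1$. Suppose that, with positive probability, the root lies in an infinite cluster of $\rho^2$-percolation. Then $L\ge0$, and there is $\kappa>0$ such that, for all $\eta>0$,
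\[
-\E\big(\log(L+\eta)\big)_{oo}\ge\frac12\E\sum_{j\sim o}\log(1-\rho_{oj}^2)+\kappa-\eta.
\]
\end{lem}

\begin{proof}
On each edge write $r=1-\rho^2$. With $v'$ the parent of $v$,
\begin{equation}\label{eq:form}
x^{\mathsf T}Lx=x_o^2+\sum_{v\ne o}(x_v-\rho_{vv'}x_{v'})^2/r_{vv'},
\end{equation}
so $L\ge0$. Let $G=(L+\eta)^{-1}$. For an edge $ij$, let $L^{i\to j}$ be the matrix \eqref{eq:L} of the component of $i$ after $ij$ is deleted. Define $s_{i\to j}$ and $\tau_{i\to j}$ by
\[
\frac1{1+s_{i\to j}}=(L^{i\to j}+\eta)^{-1}_{ii},\qquad\tau_{i\to j}=\frac{\rho_{ij}^2s_{i\to j}}{1+r_{ij}s_{i\to j}}.
\]
By \eqref{eq:form}, $s_{i\to j}\ge\eta$. For a fixed edge, set $a=1+rs_{i\to j}$ and $a'=1+rs_{j\to i}$, and let $G_{[ij]}$ be the $2\times2$ block of $G$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
s_{i\to j}=\eta+\sum_{k\sim i,\,k\ne j}\tau_{k\to i},\qquad\frac1{G_{ii}}=1+\eta+\sum_{k\sim i}\tau_{k\to i},\qquad G_{[ij]}^{-1}=\frac1r\begin{pmatrix}a&-\rho\\-\rho&a'\end{pmatrix}.
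\end{equation}

\emph{Step 1: a local formula.} We claim that
\begin{equation}\label{eq:bethe}
-\E\big(\log(L+\eta)\big)_{oo}=\E\Big[\log G_{oo}+\frac12\sum_{j\sim o}\log\frac{\det G_{[oj]}}{G_{oo}G_{jj}}\Big].
\end{equation}
Both sides equal $-\log\eta+O(1/\eta)$ for large $\eta$. By \eqref{eq:schur}, $(G_{[oj]}^{-1})_{oj}=L_{oj}$ and
\[
\frac1{G_{oo}}+\sum_{j\sim o}\Big((G_{[oj]}^{-1})_{oo}-\frac1{G_{oo}}\Big)=L_{oo}+\eta.
\]
By mass transport, the $\eta$-derivative of the right side of \eqref{eq:bethe} is therefore $\E((L+\eta)\partial_\eta G)_{oo}=-\E G_{oo}$. This is also the derivative of the left side, which proves the claim.

\emph{Step 2: an inequality on each edge.} Let $t=\rho^2/r$ and $z=1+t(1-1/(aa'))$, so that $1\le z\le1+t$. By \eqref{eq:schur},
\[
\frac{\det G_{[ij]}}{G_{ii}G_{jj}}=rz,\qquad\frac1{G_{ii}}=az,\qquad\frac1{G_{jj}}=a'z,\qquad\tau_{j\to i}=t\Big(1-\frac1{a'}\Big).
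\]
Let $\ell(x)=\log x/(x-1)$, with $\ell(1)=1$. Both $\ell(x)$ and $\sqrt x\,\ell(x)$ decrease on $[1,\infty)$. By \eqref{eq:schur},
\[
-\log G_{oo}\le\eta+\sum_{j\sim o}\tau_{j\to o}\,\ell(1/G_{oo}).
\]
We symmetrize this sum by mass transport. It follows that \eqref{eq:bethe} is at least $\frac12\E\sum_{j\sim o}(\log r_{oj}+g_{oj})-\eta$, where
\[
g=t\Big[\Big(1-\frac1{aa'}\Big)\ell(z)-\Big(1-\frac1{a'}\Big)\ell(az)-\Big(1-\frac1a\Big)\ell(a'z)\Big].
\]
Put $x=a^{-1/2}$ and $y=a'^{-1/2}$. Then $\ell(az)\le x\ell(z)$, $\ell(a'z)\le y\ell(z)$, and $t\ell(z)\ge\log(1+t)\ge\rho^2$. Hence
\begin{equation}\label{eq:gap}
g\ge t\ell(z)\big[1-x^2y^2-(1-y^2)x-(1-x^2)y\big]\ge\rho^2(1-x)(1-y)(1-xy),
\end{equation}
since the bracket equals $(1-x)(1-y)(1-xy)$. The right side is nonnegative and increasing in $s_{i\to j}$ and $s_{j\to i}$.

\emph{Step 3: a bound uniform in $\eta$.} Given the marked tree, let $P_{i\to j}$ be the probability that the cluster of $i$ is infinite after $ij$ is deleted. For $s\ge0$,
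\[
r+\rho^2e^{-2s}\ge\exp\Big(-\frac{2\rho^2s}{1+rs}\Big).
\]
Indeed, the two sides agree at $s=0$, and their logarithmic derivatives are ordered because $(1+rs)^2\le\rho^2+re^{2s}$.

Let $M_n$ be the number of vertices of this cluster at distance less than $n$ from $i$. By the last inequality, \eqref{eq:schur}, and induction on $n$, the percolation average of $e^{-2\eta M_n}$ is at least $e^{-2s_{i\to j}}$. Letting $n\to\infty$ gives $1-P_{i\to j}\ge e^{-2s_{i\to j}}$. So $s_{i\to j}\ge P_{i\to j}/2$ for every $\eta$.

By \eqref{eq:gap}, it remains to find, with positive probability, an edge at the root with $\rho_{oj}\ne0$ and $P_{o\to j}P_{j\to o}>0$. By unimodularity it suffices to find such an edge anywhere. Call $v\ne o$ \emph{alive} if $P_{v\to v'}>0$ and all marks between $o$ and $v$ are nonzero. The alive vertices form a subtree together with $o$, and almost surely every infinite open ray from $o$ lies in it. A single ray is open with probability zero. So if the root percolates with positive probability, some vertex $w$ has two alive children $v_1,v_2$. The edge $wv_1$ has the required properties.
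\end{proof}

\begin{proof}[Proof of Theorem \ref{AT}]
Suppose that replica symmetry is not broken, and take $E_N$, $\Gamma$, and $\pi$ from Lemma \ref{lem:local}. All expectations at finite $N$ are conditional on $E_N$. The law $\pi$ is unstable. Lemma \ref{lem:perc} involves only countably many pairs $(\epsilon,d)$, so for one deterministic pair the tree $\cT_{\epsilon,d}$ percolates with positive probability. It is the local limit of $\cG_{\epsilon,d}$, hence unimodular. Its marks are bounded by $\rho_0=\tanh(\beta/\epsilon)$. Let $L$ and $\kappa$ be as in Lemma \ref{lem:treedet}.

Mark each edge of $\cG_{\epsilon,d}$ with the point of $[-\rho_0,\rho_0]$ nearest to $\Gamma_{ij}$, and let $L_N$ be the matrix \eqref{eq:L}. There is a constant $M$ with $\|L_N\|,\|L\|\le M$. Fix $n$ such that $\eta=M/(2n)<\kappa$, and define the polynomials
\[
p(x)=(1-x/M)^n,\qquad q(x)=\frac{1-p(x)^2}x=\frac1M\sum_{k=0}^{2n-1}(1-x/M)^k.
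\]
Then $q\ge1/M$ on $[-M,M]$. On $[0,M]$ we have $p(x)^2\le(1+x/\eta)^{-1}$, and so $q(x)\ge1/(x+\eta)$. Set
\[
\widetilde\Gamma=p(L_N)\,\Gamma\,p(L_N)+q(L_N).
\]
Since $\widetilde\Gamma\ge q(L_N)$, local convergence and polynomial approximation of $\log q$ give
\begin{equation}\label{eq:lower}
\liminf\frac1N\E\log\det\widetilde\Gamma\ge\E\big(\log q(L)\big)_{oo}\ge\frac12\E\sum_{j\sim o}\log(1-\rho_{oj}^2)+\kappa-\eta.
\end{equation}

We now bound the same quantity from above. On the tree, the matrix $\rho=(\rho_{vw})$ is multiplicative along paths. By \eqref{eq:L}, this implies $L\rho=\rho L=I$ entry by entry. Consequently $p(L)\rho\,p(L)+q(L)=\rho$, where all sums involved are finite.

For $i=j$ or $i\sim j$, the entry $\widetilde\Gamma_{ij}$ is a continuous function of the entries of $\Gamma$ in a ball of fixed radius. By Lemma \ref{lem:local}(ii), at a uniform vertex $i$ we thus have $\widetilde\Gamma_{ii}\to1$ and $\sum_{j\sim i}|\widetilde\Gamma_{ij}-\Gamma_{ij}|\to0$ in probability. Furthermore $\widetilde\Gamma\ge I/M$, the entries of $\widetilde\Gamma$ are uniformly bounded, and
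\[
\|\widetilde\Gamma\|_{\HS}\le C\|\Gamma\|_{\HS}+C\sqrt N=o(N)
\]
in probability. We normalize $\widetilde\Gamma$ to have unit diagonal and apply Lemma \ref{lem:det}, with arbitrarily small $\delta$, to the subgraph $\cG_{\epsilon,d}$ of $\cG_\epsilon$. This gives
\[
\limsup\frac1N\E\log\det\widetilde\Gamma\le\frac12\E\sum_{j\sim o}\log(1-\rho_{oj}^2),
\]
which contradicts \eqref{eq:lower}.
\end{proof}

\appendix

\section{Proofs of technical lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:W}]
We have $|b(t,x)|\le|b(t,0)|=\tanh\beta|t|$. Dominated convergence gives the continuity, and scaling gives the value of $W(0)$. For the lower bound, use $|b(t,x)|\ge\tanh1$ for $|t|\ge|x|+1/\beta$. For $|t|\le|x|/2$ we have $|b(t,x)|\le\beta|t|\sech^2(\beta x/2)\le C|t|/|x|$. So $W(x)\le C|x|^{-\alpha}$ by \eqref{eq:tail}. Together with $W\le W(0)$, this gives the upper bound.
\end{proof}

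\begin{proof}[Proof of Lemma \ref{lem:local}]
\emph{Step 1: removing the largest eigenvalue.} Let $A=(\la\sigma_i\sigma_j\ra)$. We construct a vector $m$ with $A-mm^{\mathsf T}\ge0$, and a measure called the \emph{reference state}. The reference state agrees with the Gibbs measure on all functions if $H>0$, and on even functions if $H=0$. Its covariance matrix $\Sigma$ will satisfy
\begin{equation}\label{eq:pure}
\|A-mm^{\mathsf T}\|\le3NV_N^{1/4},\qquad\|\Sigma\|\le3NV_N^{1/4}.
\end{equation}
If $H>0$, take $m=\la\sigma\ra$ and the Gibbs measure itself, and use \eqref{eq:varR}.

If $H=0$, let $q_1\ge q_2$ be the two largest eigenvalues of $A/N$. Let $v_1,v_2$ be orthonormal eigenvectors for them, with any choice made uniformly at random. Set $m=\sqrt{Nq_1}\,v_1$ and $X_k=v_k\cdot\sigma/\sqrt N$. The reference state is the law of $\sgn(X_1)\sigma$, with $\sgn0=1$.

By \eqref{eq:varR} for the $N^2$ variables $\sigma_i\sigma_j$, the covariance of any two products $X_kX_l$ is at most $V_N^{1/2}$ in modulus. Since $\la X_1X_2\ra=0$,
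\[
q_2^2\le q_1q_2\le\la X_1^2X_2^2\ra+V_N^{1/2}\le2V_N^{1/2},\qquad\Var|X_1|\le\la|X_1^2-q_1|\ra\le V_N^{1/4}.
\]
The norm of $\Sigma$ is at most the sum of the norms of its compressions to $v_1$ and $v_1^\perp$. These are $N\Var|X_1|$ and at most $Nq_2$. This proves \eqref{eq:pure}. Note that $|m_i|\le1$ in both cases.

In the reference state, $\sum_j\Cov(F,\sigma_j)^2\le\|\Sigma\|$ whenever $|F|\le1$. By induction on $k$, the joint law of $k$ uniformly chosen spins is therefore within $C_kV_N^{1/8}+o(1)$ of the product of its marginals, in expected total variation.

Let $\nu_N$ be the empirical law of the $|m_i|$. By assumption, along a subsequence, $(V_N,\nu_N)\Rightarrow(V,\nu)$ with $\P(V=0)>0$.

\emph{Step 2: deleting finitely many spins.} Fix a finite set $U$ of sites. We work under one of two kinds of law. The first is $\P$, and then we set $U_0=\emptyset$. For the second, fix a rooted tree on $U$ of depth at most $r$, and let $U_0$ be its vertices at depth less than $r$. We condition on the event that the edges of $\cG_\epsilon$ touching $U_0$ are exactly those of this tree. In both cases the couplings are independent and symmetric, and those inside $U^c$ have their original law.

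A prime refers to the system on $U^c$ alone. Let $x=(x_j)_{j\notin U}$ be the mean of its reference state, and let $\nu_N'$ be the empirical law of the $|x_j|$. Put $\theta_{vj}=\tanh\beta J_{vj}$. The Gibbs marginal on $U^c$ has density $\varrho=w/\la w\ra'$ with respect to $\la\cdot\ra'$. Here $w$ is the average of
\[
\prod_{v\in U,\ j\notin U}(1+\theta_{vj}\sigma_v\sigma_j)
\]
under the Gibbs measure of the system on $U$ alone.

For fixed $\sigma$, the law of this product does not depend on $\sigma$, and its second moment is $\prod(1+\E\theta_{vj}^2)\le C$. Its logarithm is tight. Indeed, the couplings above $1$ are tight in number and size, and the others contribute bounded mean and variance. So $\log w$ is tight under $\E\la\cdot\ra'$. Since $\P(\la w\ra'<\delta)\le2\E\la\1\{w<2\delta\}\ra'$, the variable $\log\la w\ra'$ is tight as well. Hence $\la\varrho^2\ra'$ is tight, and $\log\varrho$ is tight under $\E\la\cdot\ra'$.

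The variance $V_N$ is the mean of a function of four samples with values in $[0,2]$. Therefore, for each $\delta>0$,
\[
V_N\le2(\la\varrho^2\ra')^2\sqrt{V_N'}+o(1),\qquad V_N'\le\delta^{-4}V_N+8\la\1\{\varrho<\delta\}\ra'+o(1).
\]
It follows that $\{V=0\}=\{V'=0\}$ almost surely, for every joint subsequential limit $(V,V')$.

\emph{Step 3: the cavity computation.} Write $\xi_N\approx\xi_N'$ if, for all $\delta>0$,
\[
\lim_{\delta'\downarrow0}\limsup_N\P(|\xi_N-\xi_N'|>\delta,\ V_N'\le\delta')=0.
\]
Let $\la\cdot\ra_z$ be the Ising measure on $U$ with couplings $J$ and fields
\[
z_v=H+\beta^{-1}\sum_{j\notin U}\artanh(\theta_{vj}x_j).
\]
Let $j,j'\notin U$ be uniform. Let $F$ be a function of $(\sigma_U,\sigma_j,\sigma_{j'})$, assumed even if $H=0$. We claim that
\begin{equation}\label{eq:cavity}
\la F\ra\approx\la F\ra_{z,x},
\end{equation}
where on the right $\sigma_U$, $\sigma_j$, $\sigma_{j'}$ are independent, with law $\la\cdot\ra_z$ and means $x_j$, $x_{j'}$.

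First delete the couplings between $U$ and $U^c$ of modulus less than $\gamma$. The sum of their squares has mean $O(\gamma^{2-\alpha})$. Restoring them multiplies the Gibbs weights by $\prod(1+\theta_{vj}\sigma_v\sigma_j)$. Over their signs, this product has mean $1$ and variance $\prod(1+\theta_{vj}^2)-1$. So the deletion changes the Gibbs measure in total variation by an amount that vanishes in probability as $\gamma\downarrow0$, uniformly in $N$. The same is true of the change in $z_v$, by a second moment bound.

The remaining couplings between $U$ and $U^c$ are tight in number and size. With high probability their endpoints in $U^c$ are distinct, and they are uniform and independent of the primed system. Now $\la F\ra$ is a ratio of two $\la\cdot\ra'$-averages of functions of these spins and of $\sigma_j,\sigma_{j'}$. The logarithm of the denominator is tight, and both functions are even if $H=0$. By Step 1, we may replace $\la\cdot\ra'$ by the reference state, and then by the product measure with means $x$. Summing over the endpoints gives \eqref{eq:cavity}.

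In particular, $A_{vw}\approx\la\sigma_v\sigma_w\ra_z$ for $v,w\in U$. Extend $x$ by zero on $U$. If $H>0$, then \eqref{eq:cavity} also gives $m_v\approx\la\sigma_v\ra_z$ and $|m-x|^2/N\approx0$.

If $H=0$, it gives $A_{vj}\approx\la\sigma_v\ra_zx_j$ and $\|A-xx^{\mathsf T}\|_{\HS}/N\approx0$. Since $mm^{\mathsf T}$ is a best rank-one approximation of $A$, we get $\|mm^{\mathsf T}-xx^{\mathsf T}\|_{\HS}/N\approx0$. Let $\varepsilon=\sgn(m\cdot x)$. Then $|m-\varepsilon x|^4\le2\|mm^{\mathsf T}-xx^{\mathsf T}\|^2_{\HS}$, so $|m-\varepsilon x|^2/N\approx0$. Therefore
\[
q_1m_v=\frac1N\sum_jA_{vj}m_j\approx\varepsilon q_1\la\sigma_v\ra_z,\qquad v\in U.
\]

\emph{Step 4: identification of the limit.} Take any joint subsequential limit of the variables above. On $\{V=0\}=\{V'=0\}$ we have $\nu=\nu'$. Given $(V',\nu')$, the $z_v$ are independent of each other and of the couplings in $U$. By Poisson approximation and the truncation in Step 3, $z_v$ is distributed as
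\begin{equation}\label{eq:z}
H+\beta^{-1}\sum_k\artanh(\tanh(\beta t_k)\,x_k).
\end{equation}
Here the $x_k$ are independent with law $\nu'$, and $(t_k)$ is Poisson with intensity $\mu$, with the strong points removed if $v\in U_0$. The primed system has the same distribution under both kinds of law. Hence the law of $\nu'$ on $\{V'=0\}$ is always the unconditioned law of $\nu$ on $\{V=0\}$.

Let $\pi$ be the law of \eqref{eq:z} with $\nu'=\nu$ and no points removed. Take $U=\{1\}$ under $\P$. By exchangeability, the limit of $|m_1|$ has conditional law $\nu$, given $\nu$ and $\{V=0\}$. By Step 3 it equals $|\tanh\beta z_1|$, except possibly when $H=0$ and $\lim q_1=\int x^2\dd\nu=0$. So $\nu$ is the law of $|\tanh\beta h|$ under $\pi$, which means that $\pi$ is a cavity law. In the exceptional case $\pi=\delta_0$, which is also a cavity law. In that case $\la\sigma_v\ra_z=0$, and the limit of $m$ vanishes at the root, hence everywhere by unimodularity.

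Now take the second kind of law. By exchangeability, it describes the ball around a uniform vertex given its shape, and the shape converges to that of the ball in $\cT_\epsilon$. The fields \eqref{eq:z} are exactly those in the definition of the Ising measure on a subtree of $\cT$. So, on $\{V=0\}$, the entries of $A-mm^{\mathsf T}$ in the ball converge to the covariances on the tree.

Finally, let $E_N=\{V_N\le\delta_N\}$, where $\delta_N\to0$ so slowly that $\P(E_N)\to\P(V=0)$. Conditioning on $E_N$ corresponds in the limit to conditioning on $V=0$. Let $\Gamma$ be $A-mm^{\mathsf T}+I/N$, normalized to have unit diagonal. The variances on the tree are positive, so (ii) follows. By \eqref{eq:pure}, $\|A-mm^{\mathsf T}\|_{\HS}^2\le3N^2\delta_N^{1/4}$ on $E_N$. The limiting fraction of sites with $1-m_i^2<\delta$ tends to zero with $\delta$, and $|\Gamma_{ij}|\le1$. This gives (i).
\end{proof}

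\begin{proof}[Proof of Lemma \ref{lem:det}]
Constants here depend only on $c$ and $d$. Fix a large integer $k$. For $x,y\in\R^k$, let $t(x,y)$ be the inner product of their projections to the unit sphere. Define
\[
f(t)=-\tfrac12\log\big(1-\min(t^2,(1-c)^2)\big),\qquad\psi(x,y)=k^{-1}\exp\big((k-3)f(t(x,y))\big).
\]
For independent standard Gaussian vectors, $t(x,y)$ has density $c_k(1-t^2)^{(k-3)/2}$ with $c_k\le\sqrt k$. So $\E\psi\le1$. Let $\gamma$ be the standard Gaussian measure on $(\R^k)^N$, and consider
\[
Z=\int_{\mathcal A}\prod_{ij\in\cG}\psi(x_i,x_j)\,\dd\gamma,\qquad\mathcal A=\Big\{x:\sum_{i<j}\psi(x_i,x_j)\le4N^2\Big\}.
\]
Averaging over $\cG$ gives $\E Z\le\sup_{\mathcal A}\prod_{i<j}(1+d\psi(x_i,x_j)/N)\le e^{4dN}$. So with high probability $Z\le e^{5dN}$ and $\cG$ has at most $dN$ edges. We fix such a graph.

Let $\Gamma$ be as in the lemma, so that $|\Gamma_{ij}|\le1-c$ for $i\ne j$. Let $Q$ be the centered Gaussian measure with covariance $\Gamma\otimes I_k$. The mean $\E_Q\psi(x_i,x_j)$ is a bounded continuous function of $\Gamma_{ij}$, and it is at most $1$ at zero. If $\delta'$ is small in terms of $k$, the sum of these means is at most $N^2$. Hence $Q(\mathcal A)\ge3/4$.

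The function $f$ is bounded and Lipschitz, and $\E_Q|t(x_i,x_j)-\Gamma_{ij}|\le C/\sqrt k$. Also,
\[
-\log\frac{\dd Q}{\dd\gamma}=\frac k2\log\det\Gamma+\frac12\Big(x^{\mathsf T}(\Gamma^{-1}\otimes I_k)x-Nk\Big)-\frac12\sum_i(|x_i|^2-k).
\]
Under $Q$, the quadratic form is $\chi^2_{Nk}$ and each $|x_i|^2$ is $\chi^2_k$. Define
\[
\Xi=\sum_{ij\in\cG}\log\psi(x_i,x_j)-\log\frac{\dd Q}{\dd\gamma},\qquad\Delta=\log\det\Gamma-\sum_{ij\in\cG}\log(1-\Gamma_{ij}^2).
\]
These estimates give $\E_Q|\Xi-k\Delta/2|\le C\sqrt k\,N$. By Markov's inequality,
\[
e^{5dN}\ge Z=\E_Q[\1_{\mathcal A}e^\Xi]\ge\tfrac12\exp\big(k\Delta/2-4C\sqrt k\,N\big).
\]
Thus $\Delta\le C'N/\sqrt k$, and we choose $k$ with $C'/\sqrt k\le\delta$.
\end{proof}

\end{document}
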